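\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Orthogonal Polynomials, Random Backgrounds and Asymptotic Solitons of the Korteweg--de Vries Equation with Arbitrary Step-like Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
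We study the leading edge of the dispersive shock wave of the Korteweg--de Vries equation. The initial function decays on the right, while on the left it is only required to be bounded from below on average. The splitting of the edge into asymptotic solitons has been known for special backgrounds, such as constant and finite-gap ones. We prove that it takes place for every background with negative essential spectrum, uniformly up to distance $o(t)$ behind the edge. The position of each soliton is found, with error $o(1)$, from the norm of an orthogonal polynomial of the spectral measure. The classical logarithmic law for the positions holds exactly when this measure obeys a power law at its end point, and then the polynomials become generalized Laguerre polynomials. For a random sequence of rectangular pulses the law is different. The edge is delayed by a distance of order $t/\ln^2t$, and on the scale $t/\ln^3t$ the solitons form a Poisson process.
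\end{abstract}

\tableofcontents

\section{Introduction}

A step in the initial data of the Korteweg--de Vries (KdV) equation develops into a dispersive shock wave \cite{GP}. Khruslov \cite{Kh} proved that the leading edge of this wave splits into a train of solitons of equal amplitude, with gaps growing like $\ln t$. These \emph{asymptotic solitons} are produced by the end point of the continuous spectrum. The phenomenon was studied further in \cite{Ve} and extended to finite-gap backgrounds, to other equations, and to some solutions built from prescribed spectral densities, see \cite{KK,KS}. Long-time asymptotics for step-like data and soliton gases have also been obtained by Riemann--Hilbert methods \cite{EGKT,GGJM,ZY,CFWYZ}, recently with random scattering data for the Toda lattice \cite{MP}. The location of solitons inside a dense gas is discussed in \cite{Do}.

These works on step-like solutions start from an explicit background or from explicit spectral data. The Cauchy problem, however, is solvable with no pattern of behavior at $-\infty$ at all \cite{GR}. The spectrum may then be a Cantor set, or dense pure point. This raises two questions. Does the edge split into solitons for every such initial function? If so, where are the solitons, in particular when the background is almost periodic or random? To our knowledge both questions have been open. We answer them here.

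We take our starting point from Kotlyarov and Minakov \cite{KM} and the preceding work of Bertola and Minakov \cite{BM}. They reduce the problem near the end point of the spectrum to Laguerre polynomials. The degree of the polynomial counts the solitons ahead of the observer, and the next soliton stands where its rescaled norm is of order one. We show that this rule survives when the Laguerre weight is replaced by an arbitrary spectral measure. No local parametrix is available in this generality, and we work with the eigenvalues of the Marchenko operator instead.

More precisely, consider the problem
\begin{equation}\label{kdv}
q_t-6qq_x+q_{xxx}=0,\qquad q(x,0)=q_0(x),
\end{equation}
where $q_0$ is real, locally integrable, and
\begin{equation}\label{hyp}
\sup_{a\in\R}\int_a^{a+1}\max(-q_0,0)\dd x<\infty,\qquad \int_0^\infty x^3|q_0|\dd x<\infty .
\end{equation}
By a theorem of Grudsky and Rybkin \cite[Theorem 1.1]{GR}, the classical solutions $q^b$ with initial data $q_0\mathbf 1_{(-b,\infty)}$ converge as $b\to\infty$, locally uniformly for $t>0$, to a classical solution $q$. This is the solution that we study.

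Let $L=-\partial_x^2+q_0$, and let $-c^2$ be the bottom of its essential spectrum. We assume that $c>0$. Denote by $-c_1^2<-c_2^2<\dots$ the eigenvalues of $L$ below $-c^2$. If there are only finitely many of them, or none, put $c_n=c$ for the remaining $n$. Let $u(x,k)$, $\Re k\ge0$, be the solution of $Lu=-k^2u$ with $u\sim\e^{-kx}$ as $x\to+\infty$. The negative spectrum is simple. Its \emph{spectral measure} $\rho$ is defined by the requirement that $F(L)$ has the kernel
\[
\int F(-\ka^2)\,u(x,\ka)u(x',\ka)\dd\rho(\ka)
\]
for bounded $F$ with compact support in $(-\infty,0)$. Put
\begin{equation}\label{hm}
h_m(x,t)=\min_{P=\ka^m+\dots}\ \int_{\ka>c/2}P(\ka)^2\,\e^{8\ka^3t-2\ka x}\dd\rho(\ka).
\end{equation}
This is the squared norm of the monic orthogonal polynomial of degree $m$. Our main results are as follows.

\begin{thm}\label{T1}
There are functions $x_1(t)>x_2(t)>\dots$ with $x_n(t)/t\to4c_n^2$ such that, for $0<\eps<c/16$,
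\begin{equation}\label{main}
\limsup_{t\to\infty}\ \sup_{x\ge4(c-\eps)^2t}\ \Big|q(x,t)+\sum_{n\ge1}\frac{2c_n^2}{\cosh^2\big(c_n(x-x_n(t))\big)}\Big|\le C\eps ,
\end{equation}
where $C$ depends only on $c$ and $c_1$. For $t\ge t_0(\eps)$,
\begin{equation}\label{gap}
x_n(t)-x_{n+1}(t)\ge\frac1{c_1}\ln\frac{c}{8\eps}\qquad\text{whenever }x_n(t)\ge4(c-\eps)^2t .
\end{equation}
\end{thm}

Thus, in any region $x\ge4c^2t-o(t)$, the solution is uniformly asymptotic to a sum of solitons that move apart from each other.

\begin{thm}\label{T2}
For every fixed $n$,
\[
\lim_{t\to\infty}h_{n-1}(x_n(t),t)=2c_n\prod_{j<n}(c_j+c_n)^2 .
\]
This relation determines $x_n(t)$ up to $o(1)$.
\end{thm}

\begin{thm}\label{T3}
Let $c_1=c$ and $\nu>0$. The function $x_1(t)-4c^2t+\frac{\nu}{2c}\ln t$ has a finite limit as $t\to\infty$ if and only if $\rho([c-z,c])\sim\rho_0z^\nu$ as $z\downarrow0$ for some $\rho_0>0$. In this case, for every $n\ge0$,
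\begin{equation}\label{lag}
x_{n+1}(t)=4c^2t-\frac{2n+\nu}{2c}\ln(16c^2t)+\frac1{2c}\ln\frac{\rho_0\,\nu\,n!\,\Gamma(n+\nu)}{(2c)^{2n+1}}+o(1).
\end{equation}
\end{thm}

\begin{cor*}
Let $c_1=c$. Suppose that $L\varphi=-c^2\varphi$ has a positive solution on some half-line $(-\infty,x_0]$, and that $\varphi^2$ and $\varphi^{-2}$ have finite positive mean values there. Then \eqref{lag} holds. Here $\nu=\frac12$ if $\varphi$ is proportional to $u(\cdot,c)$, and $\nu=\frac32$ otherwise.
\end{cor*}

For the constant step $\nu=\frac32$, and \eqref{lag} is Khruslov's law. The Corollary extends it to every almost periodic background that has an almost periodic ground state bounded away from zero, whatever the rest of the spectrum is.

Our last result concerns a random background. Let $\ell_1,\ell_2,\dots$ be independent exponential random variables with mean $1/\lambda$. Put $y_1=0$, $y_{j+1}=y_j+\ell_j+1$, and
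\begin{equation}\label{rand}
q_0=-c^2\ \text{ on the wells }(-y_j-\ell_j,-y_j),\qquad q_0=0\ \text{ elsewhere}.
\end{equation}
Almost surely the bottom of the essential spectrum is $-c^2$, and $c_n=c$ for all $n$.

\begin{thm}\label{T4}
Let $\Lambda=\Lambda(c,\lambda)>0$ be the constant \eqref{Lambda}. Define $l_t$, $a_t$, $\omega_t$ by
\[
l_t^3\,\e^{\lambda l_t}=\Lambda t,\qquad a_t=4c^2t-\frac{4\pi^2t}{l_t^2},\qquad\omega_t=\frac{8\pi^2t}{\lambda l_t^3}.
\]
For the initial function \eqref{rand} and every $n$, the vector $\big((x_i(t)-a_t)/\omega_t\big)_{i\le n}$ converges in law to the $n$ largest points of the Poisson process with intensity $\e^{-s}\dd s$ on $\R$.
\end{thm}

\begin{rem*}
Since $\lambda l_t\sim\ln t$, the edge lags behind $4c^2t$ by $(4\pi^2\lambda^2+o(1))\,t/\ln^2t$ in probability. The gaps between the solitons are of order $t/\ln^3t$, and the first soliton has Gumbel fluctuations.
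\end{rem*}

Poisson statistics for the lowest eigenvalues of one-dimensional random operators go back to \cite{GMS}. The competition between the size of a well and its distance, which lies behind Theorem \ref{T4}, is familiar from the parabolic Anderson model \cite{BKS}.

The region in Theorem \ref{T1} cannot in general be widened to a sector, because for the constant step the solution behind the edge is a modulated elliptic wave \cite{EGKT}. We do not study that part of the wave, and we prove Theorem \ref{T4} only for the model \eqref{rand}.

\section{Eigenfunctions and the spectral measure}

A shift of $x$ does not affect our statements, so we assume that $\int_0^\infty x|q_0|\dd x\le\frac13$. The Volterra equation for $u$ then gives
\begin{equation}\label{jost}
|\e^{kx}u(x,k)-1|\le\e^{1/3}-1<\tfrac12,\qquad x\ge0,\quad\Re k\ge0 .
\end{equation}

For $0<b\le\infty$ let $L^b$ be the operator with potential $q_0\mathbf 1_{(-b,\infty)}$. Let $g^b(k)$ be the value at $(0,0)$ of the kernel of $(L^b+k^2)^{-1}$, and put $g=g^\infty$. By \eqref{hyp} there is $\beta_0>0$ with $L^b+\beta_0^2\ge\frac12(1-\partial_x^2)$ for all $b$. Hence the kernel of $(L^b+\beta_0^2)^{-1}$ is at most $1$ on the diagonal. This gives
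\begin{equation}\label{diag}
\int u(x,\ka)^2\dd\rho(\ka)\le\beta_0^2,\qquad x\in\R,
\end{equation}
and, with positive measures $\mathfrak m^b$,
\[
g^b(k)=\int\frac{\dd\mathfrak m^b(E)}{E+k^2},\qquad\int\frac{\dd\mathfrak m^b(E)}{E+\beta_0^2}\le1 .
\]
Put $\beta=\beta_0+1$. On the line $\Re k=\beta$ we get $|g^b(k)|\le C(1+|k|)^2$ uniformly in $b$. Also $g^b(k)\to g(k)$ for non-real $k^2$, since $L$ is in the limit point case at $-\infty$. For $E\ge0$ we have $|E+k^2|\ge(\Re k)^2$. Therefore
\begin{equation}\label{split}
2kg(k)=\int\frac{u(0,\ka)^2\dd\rho(\ka)}{k-\ka}+g_0(k),
\end{equation}
where $g_0$ is analytic for $\Re k>0$ and is $O((1+|k|)^3)$ in every strip $0<a\le\Re k\le\beta$.

To deal with the right tail we use a comparison potential $q^*$. It equals $q_0$ for $x>0$, a large positive constant on $(-1,0)$, and zero for $x<-1$. By \eqref{jost}, its right Jost solution at $k=0$ is positive and grows linearly at $-\infty$. So $q^*$ has no bound states and no resonance at zero.

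We recall some standard facts \cite{DT}. Write the left Jost solution of $q^*$ as $\e^{kx}\chi(x,k)$, and let $W(k)$ be the Wronskian of the two Jost solutions. Both functions are analytic in $\Re k>0$ and continuous up to the boundary, where they satisfy
\begin{equation}\label{chiW}
|\chi(y,k)|\le C(2+y)\quad(y\ge-1),\qquad|W(k)|\ge C^{-1}(1+|k|),\qquad\Re k\ge0 .
\end{equation}
The right reflection coefficient of $q^*$ at the wave number $\ii k$ is
\begin{equation}\label{rstar}
r^*(k)=-\frac1{W(k)}\int_{-1}^\infty q^*(y)\,\e^{2ky}\chi(y,k)\dd y,\qquad k\in\ii\R .
\end{equation}
Define $g^*$ for $q^*$, and $r^b$ for $L^b$ with $b<\infty$, in the same way. The scattering relation gives $2kg^b=u(0,k)\big(u(0,-k)+r^bu(0,k)\big)$, and likewise for $g^*$. Hence
\begin{equation}\label{rdiff}
r^b(k)-r^*(k)=\frac{2k\,(g^b(k)-g^*(k))}{u(0,k)^2}.
\end{equation}
The right-hand side is meromorphic in $\Re k>0$ and bounded away from its poles. The poles are the bound states of $L^b$, and the residues are their norming constants. This splitting is the one used in \cite{GR}.

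\section{The basic Marchenko operator}

Put
\[
\delta=c/2,\qquad\sigma=\rho|_{(\delta,\infty)},\qquad\theta(\ka)=4\ka^3t-\ka x .
\]
The support of $\sigma$ is an infinite subset of $[\delta,c_1]$. Let $A=A(x,t)$ be the operator on $L^2(\sigma)$ with kernel
\[
A(\ka,\ka')=\frac{\e^{\theta(\ka)+\theta(\ka')}}{\ka+\ka'} .
\]
We have $A=TT^*$, where $(Tf)(\ka)=\e^{\theta(\ka)}\int_0^\infty\e^{-\ka y}f(y)\dd y$ acts from $L^2(0,\infty)$ to $L^2(\sigma)$. Thus $A$ is positive and of trace class. It is injective because the Laplace transform is injective.

\begin{prop}\label{P1}
Let $q_\sigma=-2\partial_x^2\ln\det(1+A)$. Then $\sup_{x\ge2c^2t}|q-q_\sigma|\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
Let $\mathcal E_k$ be the operator on $L^2(0,\infty)$ with kernel $\e^{-k(y+y')}$. Its trace norm is $1/(2\Re k)$. For $b<\infty$ the Dyson formula reads $q^b=-2\partial_x^2\ln\det(1+H^b)$, see \cite{GR}. Here $H^b$ is the Marchenko operator, whose kernel is that of
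\[
\frac1{2\pi\ii}\int_{\ii\R}r^b(k)\,\e^{2\theta(k)}\mathcal E_k\dd k
\]
plus the bound state terms. Let $H^*$ be the same operator for $q^*$. We use \eqref{rdiff} and move the contour past the poles, which absorbs the bound state terms:
\begin{equation}\label{Hb}
H^b=H^*+\frac1{2\pi\ii}\int_{\Re k=\beta}\frac{2k\,(g^b-g^*)}{u(0,k)^2}\,\e^{2\theta(k)}\mathcal E_k\dd k .
\end{equation}
Note that
\[
|\e^{2\theta(a+\ii p)}|=\e^{8a^3t-2ax-24ap^2t}.
\]
By dominated convergence, $H^b$ and its $x$-derivatives converge in trace norm as $b\to\infty$. The limit $H$ is given by \eqref{Hb} with $g$ in place of $g^b$, and $q=-2\partial_x^2\ln\det(1+H)$ wherever the determinant does not vanish.

Now let $t\ge1$ and $x\ge2c^2t=8\delta^2t$. Insert \eqref{split} into the formula for $H$. In the terms with $g_0$ and $g^*$ move the contour to $\Re k=\delta/2$. In the term with $1/(k-\ka)$ move it to $\Re k=\delta/2$ if $\ka>3\delta/4$, and to $\Re k=\delta$ otherwise. The residues with $\ka>\delta$ add up to
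\[
H_\sigma:=\int\e^{2\theta(\ka)}\mathcal E_\ka\dd\sigma(\ka)=T^*T .
\]
The other residues and the shifted integrals are $O(\e^{-\delta x/2})$ in trace norm, together with two $x$-derivatives.

To estimate $H^*$, insert \eqref{rstar} and move the contour separately for each $y$. This is allowed because, by \eqref{chiW}, $\chi/W$ lies in the Hardy space $H^2$ with norm $O(2+y)$. For $y\le x/2$ we take $\Re k=\delta/2$ and gain a factor $\e^{-\delta x/4}$. For $y>x/2$ we take $k=1/y+\ii p$. Then $|\e^{2\theta(k)+2ky}|\le C\e^{-24p^2t/y}$ and $\|\mathcal E_k\|_1=y/2$. For $j\le2$ we obtain
\[
\|\partial_x^jH^*\|_1\le C\e^{-\delta x/4}+C\int_{x/2}^\infty y^2(1+y/t)\,|q_0(y)|\dd y .
\]
By \eqref{hyp}, the difference $E=H-H_\sigma$ therefore satisfies $\|\partial_x^jE\|_1\to0$ for $j\le2$, uniformly in $x\ge2c^2t$.

Finally, $\partial_x^jH_\sigma=T^*(-2\ka)^jT$ lies between $\pm(2c_1)^jH_\sigma$. It follows that $R=(1+H_\sigma)^{-1}$ and its first two $x$-derivatives are bounded uniformly in $x$ and $t$. Since
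\[
\det(1+H)=\det(1+A)\det(1+RE),
\]
the proposition follows.
\end{proof}

Let $\mu_1\ge\mu_2\ge\dots>0$ be the eigenvalues of $A$, and let $v_n$ be real orthonormal eigenvectors. We write $\ka$ also for the operator of multiplication by $\ka$, and put
\[
k_n=\langle\ka v_n,v_n\rangle\in[\delta,c_1],\qquad d_n=\|(\ka-k_n)v_n\|\le c_1 .
\]
The next proposition rests on the Lyapunov equation for $A$, a standard tool in the spectral theory of Hankel operators \cite{MPT}. Its proof also uses the trace formula of \cite{GGKM}, which we rederive.

\begin{prop}\label{P2}
For all $x$ and $t$ the eigenvalues $\mu_n$ are simple, and
\begin{gather}
\partial_x\ln\mu_n=-2k_n,\label{slope}\\
\sum_{m>n}\mu_m\le\delta^{-2}d_n^2\,\mu_n,\label{sep}\\
\Big|q_\sigma+2\sum_nk_n^2\sech^2\big(\tfrac12\ln\mu_n\big)\Big|\le C\sum_nd_n\,\e^{-|\ln\mu_n|/2},\label{sum}\\
C_n^{-1}h_{n-1}\le\mu_n\le C_nh_{n-1}.\label{comp}
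\end{gather}
The constants depend only on $c$, $c_1$ and, in \eqref{comp}, on $n$.
\end{prop}

\begin{proof}
Put $a=\e^\theta\in L^2(\sigma)$ and $a_n=\langle a,v_n\rangle$. Then $\ka A+A\ka=a\otimes a=-\partial_xA$, so
\begin{equation}\label{lyap}
\langle\ka v_m,v_n\rangle=\frac{a_ma_n}{\mu_m+\mu_n},\qquad a_n^2=2k_n\mu_n .
\end{equation}
Thus no eigenvector is orthogonal to $a$, and the eigenvalues are simple. Moreover $\partial_x\mu_n=-a_n^2$, which is \eqref{slope}. For $m>n$,
\[
\langle\ka v_m,v_n\rangle^2=\frac{4k_mk_n\mu_m\mu_n}{(\mu_m+\mu_n)^2}\ge\delta^2\frac{\mu_m}{\mu_n}.
\]
The sum of the left-hand sides over $m\ne n$ equals $d_n^2$. This proves \eqref{sep}.

In particular $\sum_{m\ge n}\mu_m\le C\mu_n$. Hence $\mu_{n+j}\le C\vartheta^j\mu_n$ for some $\vartheta<1$, and
\begin{equation}\label{geom}
\sum_{n:\ |\ln\mu_n|\ge S}\e^{-\alpha|\ln\mu_n|}\le C_\alpha\e^{-\alpha S},\qquad\alpha>0,\quad S\ge0 .
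\end{equation}

Let $\psi=(1+A)^{-1}a$. Then $\partial_x\ln\det(1+A)=-\langle a,\psi\rangle$ and $\partial_x\langle a,\psi\rangle=\langle a,\psi\rangle^2-2\langle\ka a,\psi\rangle$. Since $\langle a,\psi\rangle^2=2\langle\ka\psi,A\psi\rangle=2\langle\ka\psi,a-\psi\rangle$, we get
\[
q_\sigma=-4\langle\ka\psi,\psi\rangle=-4\sum_nk_n\psi_n^2-4\sum_n\psi_n\langle(\ka-k_n)v_n,\psi\rangle,\qquad\psi_n=\frac{a_n}{1+\mu_n}.
\]
By \eqref{lyap}, $\psi_n^2=\frac12k_n\sech^2(\frac12\ln\mu_n)$. By \eqref{geom}, $\|\psi\|\le C$. This proves \eqref{sum}.

Let $Z_m$ be the $m$-th elementary symmetric function of the $\mu_n$, and let $\Delta$ be the Vandermonde determinant. The formulas of Cauchy and Heine give
\begin{equation}\label{ZD}
Z_m=\frac1{m!}\int\frac{\Delta(\ka)^2\prod_i\e^{2\theta(\ka_i)}}{\prod_{i,j}(\ka_i+\ka_j)}\dd\sigma^m,\qquad
D_m:=\prod_{j<m}h_j=\frac1{m!}\int\Delta(\ka)^2\prod_i\e^{2\theta(\ka_i)}\dd\sigma^m .
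\end{equation}
So $Z_m$ and $D_m$ are comparable. Also
\[
\mu_1\cdots\mu_m\le Z_m\le\prod_{i\le m}\sum_{l\ge i}\mu_l\le C^m\mu_1\cdots\mu_m .
\]
Taking quotients we obtain \eqref{comp}.
\end{proof}

We define $x_n(t)$ by the equation
\[
\mu_n(x_n(t),t)=1 .
\]
By \eqref{slope} it has exactly one solution, and $x_1>x_2>\dots$.

\section{Long-time asymptotics}

\subsection{Region $x\ge4(c-\eps)^2t$}

We shall use two elementary bounds. First, if $\Pi$ is the projection onto the functions supported in a Borel set $B$, then $\mu_n\,v_n\otimes v_n\le A$ gives
\begin{equation}\label{loc}
\mu_n\|\Pi v_n\|^2\le\tr\Pi A\Pi\le C\sup_B\e^{2\theta}.
\end{equation}
Second, after removing at most $n-1$ atoms, $\sigma$ is supported in $[\delta,c_n]$. Since $\theta$ is convex in $\ka$, the min-max principle gives
\begin{equation}\label{up}
\mu_n\le C\max\big(\e^{2\theta(\delta)},\e^{2\theta(c_n)}\big).
\end{equation}

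\begin{lem}\label{L1}
Let $0<\eps\le c/8$, $t\ge t_0(\eps)$ and $x\ge4(c-\eps)^2t$. If $\mu_n\ge\e^{-t/\ln t}$, then $\|(\ka-c_n)v_n\|\le4\eps$. In particular $|k_n-c_n|\le4\eps$ and $d_n\le4\eps$.
\end{lem}

\begin{proof}
Let $J<\infty$ be the number of $j$ with $c_j>c+\eps$. These $c_j$ are isolated atoms of $\sigma$. Let $e_j$ be the corresponding unit vectors. Below, $\eta>0$ denotes constants that depend on $\eps$ and $\sigma$ but not on $x$, $t$, $n$.

Put $j=\min(n,J)$ and suppose that $j\ge1$. We have $\mu_j\ge\e^{-t/\ln t}$ and $\theta(\delta)\le-c^3t$. So \eqref{up} gives $\theta(c_j)\ge-o(t)$. By convexity, for $i\le j$,
\[
\theta(c_1)\ge\dots\ge\theta(c_j),\qquad\max_{[\delta,c_{i+1}]}\theta\le\theta(c_i)-\eta t .
\]
Compressing $A$ to the span of $e_1,\dots,e_i$ shows that $\mu_i\ge\eta\,\e^{2\theta(c_i)}$. By \eqref{loc} with $B=[\delta,c_{i+1}]$, the vector $v_i$ is within $o(1)$ of this span. Orthonormality then gives $v_i=\pm e_i+o(1)$ for all $i\le j$. This proves the lemma when $n\le J$.

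Let $n>J$. Then $v_n$ is orthogonal to $v_1,\dots,v_J$, so its part on $(c+\eps,\infty)$ is $o(1)$. On $[\delta,c-2\eps]$ we have $2\theta\le-4c^2\eps t$, so by \eqref{loc} its part there is $o(1)$ as well. On the remaining interval, $|\ka-c_n|\le3\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{up}, $x_n\le4c_n^2t+O(1)$. For small $\eps'>0$ the support of $\sigma$ has at least $n$ points in $[c_n-\eps',c_1]$. Hence $\mu_n\ge\eta\min_{[c_n-\eps',c_1]}\e^{2\theta}$ with $\eta>0$ independent of $x$ and $t$. This tends to infinity for $x\le4(c_n-2\eps')^2t$. Therefore $x_n/t\to4c_n^2$.

If $x_n\ge4(c-\eps)^2t$, then Lemma \ref{L1} and \eqref{sep} give $\mu_{n+1}(x_n,t)\le(8\eps/c)^2$. Now \eqref{gap} follows from \eqref{slope}.

Let $x\ge4(c-\eps)^2t$. By Proposition \ref{P1}, \eqref{sum}, \eqref{geom} and Lemma \ref{L1},
\[
q=-2\sum_nk_n^2\sech^2\big(\tfrac12\ln\mu_n\big)+O(\eps)+o(1).
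\]
We compare the $n$-th term with $-2c_n^2\sech^2(c_n(x-x_n))$. Put $\alpha=\delta/(2c_1)$. By \eqref{slope}, both terms are $O(\e^{-2\alpha|\ln\mu_n|})$. By \eqref{geom}, the indices with $|\ln\mu_n|>t/\ln t$ contribute $o(1)$ in total.

For the other indices, $|x-x_n|\le t/(c\ln t)$. Lemma \ref{L1} with $2\eps$ in place of $\eps$ then applies on the whole segment between $x$ and $x_n$. Integrating \eqref{slope} we get
\[
\tfrac12\ln\mu_n=-c_n(x-x_n)(1+O(\eps)).
\]
So the two terms differ by $O(\eps\,\e^{-\alpha|\ln\mu_n|})$. Summing with \eqref{geom} proves \eqref{main}.
\end{proof}

\subsection{Orthogonal polynomials of the spectral measure}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $x=x_n(t)$, and let $m=n$ or $m=n-1\ge1$. Then $\mu_m\ge1$. Lemma \ref{L1} applies with every $\eps$, so $\mu_{m+1}/\mu_m\to0$ by \eqref{sep}. Consequently $Q:=\sum_{i\le m}\mu_i^{-1}\sum_{l>m}\mu_l\to0$, and
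\[
1\le\frac{Z_m}{\mu_1\cdots\mu_m}\le\sum_{j\ge0}Q^j=1+o(1).
\]

Next, $2\theta/t$ converges uniformly on $[\delta,c_1]$ to $V(\ka)=8\ka(\ka^2-c_n^2)$. For $i\le n$ and $\delta\le\ka<c_i$ we have $V(\ka)<V(c_i)$. Any points $\ka_1>\dots>\ka_m$ in the support of $\sigma$ satisfy $\ka_i\le c_i$. Every neighborhood of $(c_1,\dots,c_m)$ has positive measure with respect to $\Delta^2\dd\sigma^m$. By Laplace's method, both integrals in \eqref{ZD} therefore concentrate at the permutations of $(c_1,\dots,c_m)$. Hence
\[
\mu_1\cdots\mu_m=(1+o(1))\,D_m\prod_{i,j\le m}(c_i+c_j)^{-1}.
\]
Dividing the formula for $m=n$ by the one for $m=n-1$, and using $\mu_n=1$, we obtain the required limit.

By \eqref{hm}, increasing $x$ by $s>0$ decreases $\ln h_{n-1}$ by at least $2\delta s$. So the limit determines $x_n$ up to $o(1)$.
\end{proof}

\subsection{Generalized Laguerre polynomials of index $\nu-1$}

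\begin{proof}[Proof of Theorem \ref{T3}]
Put $x=4c^2t-s$ with $s=O(\ln t)$. Make the change of variable $\ka=c-z$, and let $\tau=16c^2t$ and $\mathcal M(z)=\sigma([c-z,c])$. Then
\[
2\theta=2cs-2zs-8tz(c-z)(2c-z).
\]
For $z\le t^{-2/3}$ this equals $2cs-\tau z+o(1)$. For $t^{-2/3}\le z\le c/2$ and large $t$ it is at most $2cs-5c^2t^{1/3}$. Hence, for fixed $j$,
\begin{equation}\label{mom}
\e^{-2cs}\int z^j\e^{2\theta}\dd\sigma=(1+o(1))\int z^j\e^{-\tau z}\dd\mathcal M(z)+O(t^{-\infty}).
\end{equation}

Suppose that $x_1-4c^2t+\frac\nu{2c}\ln t$ converges. By Theorem \ref{T2} and \eqref{mom} with $j=0$, the Laplace transform of $\mathcal M$ is asymptotic to a positive multiple of $\tau^{-\nu}$. Karamata's Tauberian theorem \cite[\S1.7]{BGT} gives $\mathcal M(z)\sim\rho_0z^\nu$.

Conversely, let $\mathcal M(z)\sim\rho_0z^\nu$. Then the right-hand side of \eqref{mom} is asymptotic to $\rho_0\nu\,\Gamma(\nu+j)\tau^{-\nu-j}$. In the variable $\zeta=\tau z$ these are, up to a common factor, the moments of the Laguerre weight $\zeta^{\nu-1}\e^{-\zeta}$. The monic Laguerre polynomial of degree $n$ has squared norm $n!\,\Gamma(n+\nu)$. Since $h_n$ is a quotient of Hankel determinants,
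\[
h_n=(1+o(1))\,\e^{2cs}\rho_0\,\nu\,n!\,\Gamma(n+\nu)\,\tau^{-2n-\nu}.
\]
By Theorem \ref{T2}, $x_{n+1}$ is found by equating this to $(2c)^{2n+1}$. This gives \eqref{lag}.
\end{proof}

\begin{proof}[Proof of the Corollary]
We use the scaling argument known for Krein strings \cite{Ka}. Let $M_\pm$ be the mean values of $\varphi^{\pm2}$. For $k^2=c^2+\eta$ with $\eta>0$, write the Weyl solution at $-\infty$ as $\varphi v$. Then $(\varphi^2v')'=\eta\varphi^2v$, and $v$ is positive and increasing. In the variable $X=\sqrt\eta\,(x-x_0)$, the function $R=\varphi^2v'/(\sqrt\eta\,v)\ge0$ satisfies
\[
R_X=\varphi^2-\varphi^{-2}R^2 .
\]
So $R(0)$ lies between the values at $0$ of the solutions with $R(-S)=0$ and $R(-S)=\infty$. As $\eta\downarrow0$, the primitives in $X$ of $\varphi^{\pm2}$ converge to $M_\pm X$. The corresponding linear systems converge, and the two values tend to $\sqrt{M_+/M_-}$ times $\tanh$ and $\coth$ of $\sqrt{M_+M_-}\,S$. Letting $S\to\infty$ we get $R(0)\to\sqrt{M_+/M_-}$.

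Since $L\ge-c^2$, the function $u(\cdot,c)$ has no zeros. Therefore the Green function $G(\eta)$ of $L+k^2$ at $(x_0,x_0)$ satisfies
\[
\frac1{G(\eta)}=w_0+(w_1+o(1))\sqrt\eta,\qquad w_0=\Big(\frac{\varphi'}\varphi-\frac{u'(\cdot,c)}{u(\cdot,c)}\Big)(x_0)\ge0,\qquad w_1>0 .
\]
Write $G(\eta)=\int\dd\mathfrak n(E)/(E+\eta)$. Near $E=0$, the measure $\mathfrak n$ is the image of $u(x_0,\ka)^2\dd\rho$ under $E=c^2-\ka^2$.

If $w_0=0$, then $G\sim\eta^{-1/2}/w_1$. The Tauberian theorem for Stieltjes transforms \cite[\S1.7]{BGT} gives $\mathfrak n([0,E])\sim CE^{1/2}$. If $w_0>0$, we apply the same theorem to $(G(0)-G(\eta))/\eta$, which is the Stieltjes transform of $\dd\mathfrak n/E$. This gives $\mathfrak n([0,E])\sim CE^{3/2}$. In both cases Theorem \ref{T3} applies.
\end{proof}

\subsection{Random background}

From now on $q_0$ is given by \eqref{rand}. The zeros $\ka>0$ of $u(-y,\cdot)$ correspond to the eigenvalues $-\ka^2$ of the Dirichlet problem on $(-y,\infty)$, and there are no other zeros in $\Re k>0$. Put $\Phi(y)=u(-y,c)$. Since $q_0+c^2\ge0$, this function is positive and increasing.

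\subsubsection{Two estimates of the spectral measure}

We first show that
\begin{equation}\label{growth}
|u(-y,k)|\le\Phi(y)\exp\big(y\,|k^2-c^2|^{1/2}\big),\qquad y\ge0,\quad\Re k>0 .
\end{equation}
Let $\eta=|k^2-c^2|$ and $\tilde k=\sqrt{c^2+\eta}$. The Volterra equation gives $|u(-y,k)|\le u(-y,\tilde k)$. Let $F$ be the difference of the logarithmic $y$-derivatives of $u(-y,\tilde k)$ and $\Phi(y)$. The Riccati equation gives $F\ge0$ and $F'\le\eta-F^2$, while $F(0)\le\sqrt\eta$. So $F\le\sqrt\eta$, and \eqref{growth} follows.

\begin{lem}\label{L2}
Let $0<\eta'<\eta\le\min(\frac12,\frac c8)$, and let $I\subset[c-\eta,c]$ be an interval. Let $P$ be the monic polynomial whose roots are the zeros of $u(-y,\cdot)$ at distance less than $\eta'$ from $I$. Then
\[
\int_IP^2\dd\rho\le C\,\Phi(y)^{-2}\exp\big(Cy\sqrt\eta\,\ln(4\eta/\eta')\big).
\]
\end{lem}

\begin{proof}
Put $f(k)=u(-y,k)/\Phi(y)$. Then $f(c)=1$, and by \eqref{growth} $|f|\le\e^K$ for $|k-c|\le4\eta$, with $K=Cy\sqrt\eta$. By Jensen's formula, $f$ has $N\le K/\ln2$ zeros $\zeta_i$ in $|k-c|\le2\eta$.

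The function $f_1(k)=f(k)\prod_i(c-\zeta_i)/(k-\zeta_i)$ has no zeros in this disk. It satisfies $f_1(c)=1$, and $|f_1|\le\e^K$ by the maximum principle in the larger disk. Harnack's inequality gives $|f_1|\ge\e^{-2K}$ on $I$. Hence
\[
|f(\ka)|\ge\e^{-2K}(\eta'/2\eta)^N|P(\ka)|,\qquad\ka\in I .
\]
It remains to apply \eqref{diag} at $x=-y$.
\end{proof}

\begin{lem}\label{L3}
Let $f_1,\dots,f_n\in H^1(\R)$ be real and orthonormal, with $f_i$ supported in $[-Y_i,0]$. Put $E=\sum_i(c^2+\langle Lf_i,f_i\rangle)$. Suppose that $t\ge1$, $0<r<c/4$ and $E+1/t\le cr/2$. Let $B\subset(0,c]^n$ be the set where $\sum_i(c^2-\ka_i^2)\le E+1/t$. Then
\[
\int_B\Delta(\ka)^2\dd\rho^n\ge\frac{r^{n(n-1)}}{C_nt}\prod_{i=1}^n\frac{\e^{-CY_i\sqrt r}}{Y_i\,\Phi(Y_i)^2}.
\]
\end{lem}

\begin{proof}
Consider the unit vector $\det[f_i(\xi_j)]/\sqrt{n!}$ in $L^2(\R^n)$, and the $n$ commuting copies of $L+c^2\ge0$ that act in the separate variables $\xi_j$. Their sum has mean value $E$ in this state. By Markov's inequality, the sum is at most $E+1/t$ with probability at least $1/(1+tE)$. On this event all $n$ energies are negative. Thus
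\[
\frac1{n!}\int_B\det[\hat f_i(\ka_j)]^2\dd\rho^n\ge\frac1{Ct},\qquad\hat f_i(k)=\int f_i(x)u(x,k)\dd x .
\]
On $B$ we have $|\ka_j-c|\le r/2$. Pass to divided differences in the columns of the determinant and estimate them by Cauchy's formula. This gives
\[
|\det[\hat f_i(\ka_j)]|\le C_n|\Delta(\ka)|\,r^{-n(n-1)/2}\prod_i\max_{|k-c|=r}|\hat f_i(k)| .
\]
By \eqref{growth}, the $i$-th maximum is at most $\sqrt{Y_i}\,\Phi(Y_i)\e^{CY_i\sqrt r}$.
\end{proof}

\subsubsection{Long wells}

At $k=c$, passing through a well of length $\ell$ and the following barrier transforms the logarithmic derivative $w$ of a solution by
\[
F_\ell(w)=F_0\Big(\frac w{1+\ell w}\Big),\qquad F_0(w)=c\,\frac{w+c\tanh c}{c+w\tanh c}.
\]
These maps send $[0,\infty]$ into $[c\tanh c,\,c\coth c]$. They contract the metric $|\ln(w/w')|$ by a factor $\vartheta<1$ that does not depend on $\ell$. Put
\[
w_j=F_{\ell_{j-1}}\circ\dots\circ F_{\ell_1}(c),\qquad w_j'=\lim_{R\to\infty}F_{\ell_{j+1}}\circ\dots\circ F_{\ell_{j+R}}(c),\qquad\xi_j=\frac1{w_j}+\frac1{w_j'} .
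\]
The variables $\xi_j$ are uniformly bounded, and $\xi_j$ is independent of $\ell_j$. As $j\to\infty$ they converge in law to a variable $\xi$.

The increment $\ln\Phi(y_{j+1})-\ln\Phi(y_j)$ is a function of $(w_j,\ell_j)$. It is uniformly Lipschitz in $\ln w_j$ and lies between $\ln\cosh c$ and $C+\ln(1+\ell_j)$. By the contraction property and the ergodic theorem, there is a constant $\gamma>0$ such that
\begin{equation}\label{lyapexp}
y^{-1}\ln\Phi(y)\to\gamma\qquad\text{almost surely}.
\end{equation}
The constant in Theorem \ref{T4} is
\begin{equation}\label{Lambda}
\Lambda=\frac{8\pi^2c\;\mathbb E\,\e^{\lambda\xi}}{\gamma\,(1+\lambda)} .
\end{equation}

We make local changes of variables near $\ka=c$. The \emph{level} $s$ of a point $\ka$, and the rescaled distance $z$, are defined by
\[
4\ka^2t=a_t+\omega_ts,\qquad y=y(z)=c\,\omega_tz/\gamma .
\]
With $p=\sqrt{c^2-\ka^2}$ we have
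\begin{equation}\label{level}
\frac\pi p=l_t\Big(1-\frac{2s}{\lambda l_t}\Big)^{-1/2}\ge l_t+\frac s\lambda ,
\end{equation}
and the two sides differ by $o(1)$ for bounded $s$. To the $j$-th well we attach the point
\[
(s_j,z_j)=\big(\lambda(\ell_j+\xi_j-l_t),\ \gamma y_j/(c\,\omega_t)\big).
\]

\begin{lem}\label{L4}
\begin{enumerate}
\item[\rm(a)] On every set $\{s>-M,\ 0\le z<M'\}$, the points $(s_j,z_j)$ converge in law to the Poisson process with intensity $\e^{-s}\dd s\dd z$.
\item[\rm(b)] Fix $M$ and $z>0$. The following holds with probability tending to one, and with errors $o(1)$ that tend to zero in probability. The zeros of $u(-y(z),\cdot)$ of level above $-M$ correspond bijectively to the wells with $s_j>-M$ and $z_j<z$, and their levels are $s_j+o(1)$. For these wells there are real normalized $f_j\in H^1$, with disjoint supports contained in $[-y_j-2l_t,0]$, such that
\[
-4t\langle Lf_j,f_j\rangle=a_t+\omega_t(s_j+o(1)).
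\]
\item[\rm(c)] For $z\ge1$, $s\ge0$ and large $t$, the probability that $u(-y(z),\cdot)$ has a zero of level at least $s$ is at most $Cz\,\e^{-s}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By the law of large numbers, the number of wells per unit of $z$ is asymptotic to $N_t=c\,\omega_t/(\gamma(1+1/\lambda))$. The definition of $l_t$ says that $N_t\,\e^{-\lambda l_t}\,\mathbb E\,\e^{\lambda\xi}=1$.

Fix a large $K$, and call a well \emph{long} if $\ell_j>l_t-K$. Since the $\ell_j$ are independent, the points $(\ell_j-l_t,\ j/N_t)$ of the long wells converge to a Poisson process. In particular, the distances between the indices of long wells tend to infinity in probability. Given the long wells, the other lengths are independent and their law tends to the original one. By the contraction property, the marks $\xi_j$ of the long wells are therefore asymptotically independent copies of $\xi$. Adding these bounded marks to the lengths gives the intensity $\e^{-s}\dd s\dd z$.

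(c) Impose Neumann conditions at the midpoints of all barriers and at $x=\frac12$. This can only lower the eigenvalues. The piece containing a well of length $\ell$ has lowest eigenvalue $p^2-c^2$, where
\[
p\ell+2\arctan\frac p{\ka\tanh(\ka/2)}=\pi .
\]
For $p\le c/2$ this implies
\begin{equation}\label{neu}
\pi/p\le\ell+C_0 .
\end{equation}
By \eqref{level}, a zero of level at least $s$ thus requires $\ell_j\ge l_t+s/\lambda-C_0$ for one of the first $y(z)+2$ wells. A union bound gives (c).

(b) Take $K$ so large that every well with $s_j>-M-1$ is long. By \eqref{neu} we may also assume that the Neumann piece of a well that is not long has no eigenvalue of level above $-M-1$.

Fix $R$. For a long well let $B_j$ be the interval consisting of this well and $R$ wells on each side, cut at the midpoints of barriers. With probability tending to one, the relevant $B_j$ are disjoint and contain neither $0$ nor $-y(z)$. The lengths of the $2R$ neighbors, and the difference $\ell_j-l_t$, are bounded in probability.

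Impose either Dirichlet or Neumann conditions at the ends of $B_j$. An eigenvalue $p^2-c^2$ with $p\le2\pi/l_t$ is a solution of
\[
p\ell_j+\arctan\frac p{w(p)}+\arctan\frac p{w'(p)}\in\pi\mathbb N .
\]
Here $w(p)$ and $w'(p)$ are the inward logarithmic derivatives, at the two ends of the long well, of the solutions that satisfy the boundary conditions. As $p\to0$ they converge to $R$-fold compositions of the maps $F_\ell$. These limits differ from $w_j$ and $w_j'$ by $O(\vartheta^R)$. So, for both boundary conditions, the lowest eigenvalue satisfies
\[
\pi/p=\ell_j+\xi_j+O(\vartheta^R)+o(1),
\]
and its level is $s_j+O(\vartheta^R)+o(1)$. The next eigenvalue has $p\ge(2-o(1))\pi/l_t$, so its level tends to $-\infty$.

Now apply Dirichlet--Neumann bracketing to the problem on $(-y(z),\infty)$. On the Dirichlet side keep only the intervals $B_j$. On the Neumann side keep also the single-well pieces outside them. Take for $f_j$ the Dirichlet ground state of $B_j$. Letting $R\to\infty$ slowly proves (b). Note that by (a), with probability tending to one, no $s_j$ is within $o(1)$ of $-M$.
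\end{proof}

\subsubsection{Upper bound for the positions}

Fix $n$. We choose a large integer $M$, then a small $\eps<1/(4n)$ with $1/\eps\in\mathbb N$, and then a small $\eps'>0$. Let $X_1\ge X_2\ge\dots$ be the numbers $s_j-z_j$ for the wells with $z_j<4M$.

The map $(s,z)\mapsto s-z$ sends the intensity $\e^{-s}\dd s\dd z$ on $\R\times\R_+$ to $\e^{-s}\dd s$. By Lemma \ref{L4}(a), as $t\to\infty$ and then $M\to\infty$, the vector $(X_1,\dots,X_n)$ converges in law to the limit stated in Theorem \ref{T4}. It remains to compare $X_i$ with
\[
\hat x_i=(x_i(t)-a_t)/\omega_t .
\]
By Lemma \ref{L4}, for large $t$ the following statements hold outside an event of arbitrarily small probability.
\begin{enumerate}
\item[(i)] $-M+1<X_n\le X_1<M-1$.
\item[(ii)] For every $m\ge0$, the function $u(-y(2^{m+2}M),\cdot)$ has no zero of level at least $2^mM-1$.
\item[(iii)] No $s_j$ with $z_j<4M$ lies within $2\eps'$ of $\eps\mathbb Z\cap[-M-1,M]$.
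\item[(iv)] The conclusions of Lemma \ref{L4}(b) hold with $M+2$ in place of $M$, for all $z\in\eps\mathbb Z\cap(0,4M]$.
\end{enumerate}

Fix $i\le n$. Let $X$ be the least point of $\eps\mathbb Z$ with $X\ge X_i+2\eps$, and put $x=a_t+\omega_tX$. At a point $\ka$ of level $s$ we have
\[
2\theta=2\ka\,\omega_t(s-X).
\]
We shall apply Lemma \ref{L2} with $\eta$ of order $l_t^{-2}$, and with $\eta'$ of order $\eps'l_t^{-3}$ so small that it corresponds to a change of level of at most $\eps'$. Then $\sqrt\eta\ln(4\eta/\eta')\to0$. By \eqref{lyapexp}, for $y=y(z)$ the bound of that lemma is
\begin{equation}\label{bd}
\exp\big(-2c\,\omega_tz\,(1-o(1))\big),\qquad\text{uniformly in }z\ge\eps .
\end{equation}
We split the support of $\sigma$ into three parts according to the level.

\emph{Levels below $X-\eps$.} Here $\e^{2\theta}\le\e^{-c\eps\omega_t}$.

\emph{Levels above $M$.} On the window $2^mM\le s\le2^{m+1}M$ use \eqref{bd} with $z=2^{m+2}M$. By (ii), $P=1$. Since $s-X\le3\cdot2^mM$, the sum over all these windows of $\int\e^{2\theta}\dd\sigma$ tends to zero.

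\emph{Levels between $X-\eps$ and $M$.} Divide this range into windows $[s_*,s_*+\eps]$ with $s_*\in\eps\mathbb Z$. For each window use \eqref{bd} with $z=s_*+2\eps-X$, and let $P_{s_*}$ be the corresponding polynomial. The integral of $P_{s_*}^2\e^{2\theta}\dd\sigma$ over the window is at most $\e^{-c\eps\omega_t}$ for large $t$. By (iii) and (iv), the roots of $P_{s_*}$ correspond to the wells with $s_j$ in the window and $z_j<z$. Such wells satisfy $s_j-z_j>X-2\eps\ge X_i$. So the product of all $P_{s_*}$ has degree at most $i-1$.

Multiply this product by a power of $\ka-c$ to get a monic polynomial of degree $i-1$, and insert it into \eqref{hm}. The three estimates show that $h_{i-1}(x,t)\to0$. By \eqref{comp}, $\mu_i(x,t)<1$ for large $t$. Therefore
\begin{equation}\label{upper}
\hat x_i\le X_i+3\eps,\qquad i\le n .
\end{equation}

\subsubsection{Lower bound for the positions}

Now take $x=a_t-M\omega_t$. Apply Lemma \ref{L3} to the functions $f_j$ of the $n$ wells that give $X_1,\dots,X_n$, with $Y=y_j+2l_t$ and $r=1/l_t$. Here $E=O(l_t^{-2})$. On the set $B$ we have
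\[
2\theta(\ka_i)=2c\,(4\ka_i^2t-x)+O(t\,l_t^{-4}),\qquad\sum_i4\ka_i^2t\ge-4t\sum_j\langle Lf_j,f_j\rangle-4 .
\]
Note that $t\,l_t^{-4}=o(\omega_t)$. By \eqref{lyapexp}, $2\ln\Phi(y_j+2l_t)=2c\,\omega_t(z_j+o(1))$. Hence \eqref{comp} and \eqref{ZD} give
\begin{equation}\label{lower}
\sum_{i\le n}\ln\mu_i(x,t)=\ln D_n+O(1)\ge2c\,\omega_t\Big(\sum_{i\le n}(X_i+M)-o(1)\Big).
\end{equation}

Since $c_1=c$, formula \eqref{slope} shows that $-2c\le\partial_x\ln\mu_i<0$. Together with \eqref{upper} this gives $\ln\mu_i(x,t)\le2c\,\omega_t(X_i+M+3\eps)$ for every $i\le n$. Subtracting $n-1$ of these inequalities from \eqref{lower}, we get
\[
\ln\mu_i(x,t)\ge2c\,\omega_t(X_i+M-3n\eps)
\]
for large $t$. The right-hand side is positive by (i). Using \eqref{slope} once more, we find
\[
\hat x_i\ge X_i-3n\eps,\qquad i\le n .
\]
Since $\eps$ and the probability of the exceptional event are arbitrarily small, this and \eqref{upper} prove Theorem \ref{T4}.\qed

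\end{document}
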